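\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\defn}[1]{\emph{#1}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tA}{\mathsf{A}}
\newcommand{\tB}{\mathsf{B}}
\newcommand{\tD}{\mathsf{D}}
\newcommand{\tE}{\mathsf{E}}
\newcommand{\tH}{\mathsf{H}}
\DeclareMathOperator{\spa}{span}
\setlist[enumerate]{label=\textup{(\roman*)}}

\title[Simplicial arrangements of large rank]{Classification and Congruence Normality of Simplicial Hyperplane Arrangements of Large Rank}
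\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cuntz, Elia, and Labb\'e showed that the lattices of regions of a simplicial arrangement are congruence normal when the arrangement comes from a finite Weyl groupoid.
In rank three, this conclusion fails for most other known simplicial arrangements.

In this article, we show that the hypothesis is superfluous in large rank.
We prove that every irreducible simplicial arrangement of rank $r\geq 15$ is the Coxeter arrangement of type $\tA_r$ or lies between those of types $\tD_r$ and $\tB_r$.
This completes the catalogue of simplicial arrangements in these ranks, and shows that all of their lattices of regions are congruence normal.
The proof uses no computer calculation and no earlier classification.
We also show that restrictions of finite Coxeter arrangements are always congruence normal.
\end{abstract}

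\maketitle

\section{Introduction}

A real hyperplane arrangement is simplicial if all of its regions are simplicial cones.
Irreducible examples are scarce, but it has proved difficult to show that any list of them is complete.
In rank~$3$, Gr\"unbaum's catalogue \cite{Gru09} has been amended several times, and Silva recently added an arrangement of $51$ lines \cite{Sil26}.
In rank~$4$, there is a catalogue by Gr\"unbaum and Shephard \cite{GS84,JP26}, and finiteness is a conjecture \cite[Conjecture~1]{Gei19}.

The existing classification theorems assume additional structure.
Cuntz and Heckenberger classified the finite Weyl groupoids, or equivalently the crystallographic arrangements \cite{Cun11,CH15}.
Cuntz and M\"ucksch classified the supersolvable simplicial arrangements \cite{CM19}, and Panov and Tahar treated large line arrangements with few double points \cite{PT24}.
In rank at least~$9$, only the following irreducible crystallographic arrangements occur \cite{CH15}:
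\begin{align*}
\tA_r&:\quad x_a=x_b \quad (0\leq a<b\leq r),\\
\tD_r^k&:\quad x_a=\pm x_b\quad (1\leq a<b\leq r),\qquad x_a=0\quad (1\leq a\leq k),
\end{align*}
where $0\leq k\leq r$ and $\tA_r$ is taken modulo its center.
We call these arrangements \defn{classical}, and we call $\tA_r$ a \defn{braid} arrangement.
Note that $\tD_r^0=\tD_r$ and $\tD_r^r=\tB_r$.

For every base region, the regions of a simplicial arrangement form a lattice \cite{BEZ90}.
These lattices are congruence normal for finite Coxeter arrangements \cite{CLM04}.
Cuntz, Elia, and Labb\'e extended this to finite Weyl groupoids of any rank \cite[Corollary~4.3]{CEL20}.
They also sorted $119$ irreducible arrangements of rank~$3$ into $55$ that are congruence normal for all base regions, $61$ that are so for some but not all, and $3$ that are so for none.

In this article, we remove the Weyl groupoid hypothesis in large rank, by proving that it holds automatically.

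\begin{theorem*}[Theorem~\ref{thm:main} and Corollary~\ref{cor:cn}]
Every irreducible simplicial arrangement of rank $r\geq15$ is linearly isomorphic to $\tA_r$ or to $\tD_r^k$ for some $0\leq k\leq r$.
Its lattice of regions is congruence normal and congruence uniform for every base region.
\end{theorem*}

To our knowledge, no unconditional classification of simplicial arrangements was previously available in any rank greater than two.
The arrangement $\tE_8$ shows that $15$ cannot be replaced by a number below~$9$.
We expect $9$ to be the correct bound, but we do not prove this: ranks $9$ to $14$ remain open.

The proof applies Euler's formula, as in Melchior's work on line arrangements \cite{Mel41}, to restrictions of rank~$3$.
Each of them has a triangle whose vertices have multiplicities $2$, $3$, and at most~$5$.
If the flat used for the restriction has enough irreducible components, such small multiplicities force some restriction of rank~$5$ to be classical.
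We then show that an irreducible simplicial arrangement with such a restriction is itself classical.
We rely throughout on the Coxeter graphs of regions, as used by Cuntz and M\"ucksch \cite{CM19}.
Playing a count in low-dimensional faces against the shape of Coxeter graphs is also reminiscent of Vinberg's dimension bound for hyperbolic reflection groups \cite{Vin84}.

The article is organized in four further sections.
Section~\ref{sec:prelim} collects facts on simple systems and their graphs.
Section~\ref{sec:recog} gives criteria for an arrangement to be classical.
Section~\ref{sec:large} proves the classification.
Section~\ref{sec:cn} derives congruence normality, from a criterion which also covers the two non-crystallographic arrangements among the $55$ mentioned above.

\section{Preliminaries}
\label{sec:prelim}

Throughout, $\A$ is a finite, central, essential, simplicial arrangement in a real vector space~$V$.
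Section~\ref{ssec:simple} introduces simple systems, Section~\ref{ssec:poly} attaches a polytope to a simple root, and Section~\ref{ssec:three} concerns rank three.
Lemmas~\ref{lem:graph} and~\ref{lem:three} are essentially known, see \cite{CM19,Mel41}; we include the short proofs.

\subsection{Simple systems and their graphs}
\label{ssec:simple}

A \defn{root} is a nonzero linear form whose kernel belongs to $\A$.
No scaling is fixed, and roots are counted up to proportionality.
The \defn{simple system} $\Delta$ of a region contains one root for each wall, positive on the region.
It is a basis of $V^*$, in which every root has only nonnegative or only nonpositive coefficients.

A \defn{flat} is a subspace $U\subseteq V^*$ spanned by roots.
The roots in $U$ form the \defn{localization} $\A_U$, and the nonzero images of roots in $V^*/U$ form the \defn{restriction} $\A/U$.
Both are simplicial \cite[Lemma~2.17]{CM19}.
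For $J\subseteq\Delta$, we write $\A_J$ and $\A/J$ when $U=\spa(J)$; these have simple systems $J$ and $\Delta\setminus J$.
Conversely, any simple systems of $\A_U$ and of $\A/U$ arise in this way from a unique region of $\A$.
If $\alpha\in\Delta$ and $W\subseteq\spa(\Delta\setminus\alpha)$ is a flat, then $\alpha$ and the induced simple system of $\A_W$ form a simple system of $\A_{W+\R\alpha}$.
The \defn{components} of a flat $U$ are the irreducible components of $\A_U$.

\begin{definition}[Graph of a simple system]
Two non-proportional roots are \defn{linked} if their span contains a third root.
The graph $\Gamma$ has node set $\Delta$, and its edges are the linked pairs.
A set of nodes is \defn{attached} to $\alpha$ if one of its elements is linked to $\alpha$.
\end{definition}

\defn{Crossing} the wall of $\alpha\in\Delta$ replaces $\alpha$ by $-\alpha$, and every other $\beta\in\Delta$ by $\beta+c\alpha$, where $c\geq0$ is the largest number for which this is a root.
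We have $c>0$ exactly when $\alpha$ and $\beta$ are linked.
The graphs of a braid arrangement are paths.

\begin{lemma}
\label{lem:graph}
\hfill
\begin{enumerate}
\item The irreducible components of $\A$ are the localizations at the connected components of $\Gamma$.
In particular, the support of every root is connected.
\item Two nodes in the same component of $\Gamma$ lie in the support of a common root.
\item Two nodes are linked in $\A/J$ if and only if they are joined in $\Gamma$ by a path with interior in~$J$.
In particular, restrictions of irreducible arrangements are irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Roots in different irreducible components are not linked.
Conversely, let $\Delta=I\sqcup J$ with no edge between $I$ and $J$, and cross $\alpha\in I$.
This changes neither $J$ nor $\spa(I)$.
For $\beta\in I\setminus\alpha$ and $\gamma\in J$, both $\{\alpha,\beta,\gamma\}$ and $\{\alpha,\beta,-\gamma\}$ are simple systems of $\A_{\{\alpha,\beta,\gamma\}}$.
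Hence $\gamma$ is the only root of this localization outside $\spa(\alpha,\beta)$, and the new graph again has no edge between the two parts.
Every root is simple for some region, so every root lies in $\spa(I)$ or $\spa(J)$.

(ii) Let $\beta_0,\dots,\beta_s$ be a shortest path between the two nodes.
We use induction on $s$, the case $s=1$ being clear.
Crossing $\beta_0$ replaces $\beta_1$ by $\beta_1'=\beta_1+c\beta_0$ with $c>0$, and fixes $\beta_2,\dots,\beta_s$.
Since $\A_{\{\beta_0,\beta_1,\beta_2\}}$ is irreducible and $\beta_2$ is not linked to $\beta_0$, it is linked to $\beta_1'$.
By induction, some root in $\spa(\beta_1',\beta_2,\dots,\beta_s)$ involves $\beta_1'$ and $\beta_s$.
Its support in $\Delta$ contains $\beta_0$ and $\beta_s$.

(iii) Apply (i) and (ii) to the localization at $J$ and the two nodes.
\end{proof}

\begin{definition}[Number of ratios]
For distinct $\alpha,\beta\in\Delta$, let $\mu(\alpha,\beta)$ be the number of values taken by the ratio of the $\alpha$- and $\beta$-coefficients, over all roots in which both are nonzero.
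\end{definition}

Thus $\A/(\Delta\setminus\{\alpha,\beta\})$ has $\mu(\alpha,\beta)+2$ hyperplanes.
The number $\mu(\alpha,\beta)$ is unchanged when we restrict by other simple roots, and does not increase when we localize.

\subsection{The polytope of a simple root}
\label{ssec:poly}

Fix $\alpha\in\Delta$ and let $U=\spa(\Delta\setminus\alpha)$.
Scale the roots outside $U$ to lie in $\alpha+U$, and let $P_\alpha$ be their convex hull.
For every region $K$ of $\A_U$, one of these roots, say $\alpha(K)$, completes the simple system of $K$ to a simple system of $\A$.
All others arise from $\alpha(K)$ by adding nonnegative combinations of the simple roots of $K$.
Hence the roots $\alpha(K)$ are the vertices of $P_\alpha$.
Taking $K$ opposite to the region of $\Delta\setminus\alpha$, we obtain a \defn{top vertex}, which maximizes all coefficients at once.

\begin{lemma}
\label{lem:product}
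If $\Gamma$ is connected, then $\dim P_\alpha=\dim U$.
If $\Delta\setminus\alpha=I\sqcup J$ with no edge between $I$ and $J$, then $P_\alpha$ is the product of the corresponding polytopes of $\A_{I\cup\alpha}$ and $\A_{J\cup\alpha}$.
\end{lemma}

\begin{proof}
Order the nodes, starting from $\alpha$, so that all initial segments are connected.
Applying Lemma~\ref{lem:graph}(ii) to each segment gives a triangular system of roots in $P_\alpha$, which proves the first claim.

For the second, write $K=K_I\times K_J$.
Crossing a wall $\beta$ of $K_I$ adds a multiple of $\beta$ to $\alpha(K)$, and crossing a wall $\gamma$ of $K_J$ adds a multiple of $\gamma$.
The two crossings commute, so the first multiple is unaffected by crossing $\gamma$, and conversely.
Thus $\alpha(K)-\alpha$ is the sum of a function of $K_I$ and a function of $K_J$.
\end{proof}

\subsection{Rank three}
\label{ssec:three}

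We view arrangements of rank~$3$ as line arrangements in the projective plane.
Two vertices are \defn{adjacent} if they are the ends of an edge.

\begin{lemma}
\label{lem:three}
Let $\A$ be irreducible of rank~$3$.
\begin{enumerate}
\item No two double points are adjacent.
\item If $Z_1$ and $Z_2$ are adjacent to a double point $Z$, one on each of its lines, then $Z_1Z_2$ is a line of $\A$.
\item Some region has vertices of multiplicities $2$, $3$, and $m$, where $3\leq m\leq5$.
\end{enumerate}
\end{lemma}

\begin{proof}
A triangle with two double points has a disconnected graph, which gives (i).
In (ii), the edges $ZZ_1$ and $ZZ_2$ are two sides of a triangle.
For (iii), Euler's formula on the sphere shows that the numbers $\frac1{m_1}+\frac1{m_2}+\frac1{m_3}-1$ sum to $4$ over all regions, where the $m_i$ are the multiplicities of the vertices.
One of these numbers is therefore positive, and we conclude by (i).
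\end{proof}

\section{Recognizing classical arrangements}
\label{sec:recog}

In Section~\ref{ssec:leaves}, we set up coordinates at a leaf of $\Gamma$.
In Sections~\ref{ssec:lift} and~\ref{ssec:ext}, we recognize classical arrangements from their restrictions and from their localizations.
In Section~\ref{ssec:few}, we study pairs of nodes with at most three ratios.

\subsection{Leaves and levels}
\label{ssec:leaves}

Let $\Gamma$ be connected, let $\kappa$ be a leaf, and let $\eta$ be its neighbor.
Let $P$ be the polytope of $\eta$ in $\A_{\Delta\setminus\kappa}$.
By Lemma~\ref{lem:product}, we may scale $\kappa$ so that $P_\eta=P+[0,1]\kappa$.
Put
\[
S:=\{p\in\spa(\Delta\setminus\kappa)~:~\kappa+p\text{ is a root}\}.
\]
Then $S$ contains $0$ and the vertices of $P$.
As supports are connected, every nonzero $p\in S$ has a positive $\eta$-coefficient $|p|$, which we call its \defn{level}.
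Moreover, $p/|p|\in P$ and $|p|\geq1$.
The number of levels is $\mu(\kappa,\eta)$, and the smallest level is~$1$.

\begin{lemma}
\label{lem:leaf3}
Suppose that $\A$ has rank~$3$, and let $a$ and $b$ be the endpoints of $P$, in either order.
\begin{enumerate}
\item If $1$ is the only level, then $\A$ is the braid arrangement with roots $b-a,\ a,\ b,\ \kappa,\ \kappa+a,\ \kappa+b$.
\item If the levels are $1<\theta$ and $\theta b\in S$, then $\theta=2$ and $a+b\in S\subseteq\{0,a,b,2a,a+b,2b\}$.
\item If the levels are $1<\theta<\theta'$, then $S$ does not contain both $\theta b$ and $\theta'a$.
\end{enumerate}
\end{lemma}

\begin{proof}
We work in the affine chart $b-a=1$, with coordinates $v=b$ and $z=-\kappa$.
The roots in $P$ give vertical lines $v=t$ with $0\leq t\leq1$, including $t=0$ and $t=1$.
The root $\kappa$ gives the line $z=0$.
A point $xa+yb\in S$ of level $\lambda$ gives the line
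\[
\ell_\lambda(x):\quad z=\lambda v-x,\qquad\text{where } 0\leq x\leq\lambda.
\]
The lines $\ell_1(0)$ and $\ell_1(1)$ are present.
The only remaining line of $\A$ is the line at infinity.
We use Lemma~\ref{lem:three}(i) and (ii) repeatedly.

(i) The point $(1,1)$ is double.
The adjacent vertices on its left and below it are joined by a line that is neither vertical nor of slope $1$, so they are $(0,0)$ and $(1,0)$.
A further vertical line or line of slope $1$ would cross one of these two edges.

(ii) The line $\ell_\theta(0)$ is present, and $(1,\theta)$ is a double point.
The adjacent vertex below it has $z\geq1$, so the line joining this vertex to the adjacent vertex on the left is $\ell_1(0)$.
These two vertices are therefore $(1,1)$ and $(0,0)$.
Hence there is no vertical line with $0<t<1$.
Also, $(1,1)$ is not double, so $\ell_\theta(\theta-1)$ is present.

The lines $\ell_\theta(0)$ and $\ell_1(1)$ meet in a double point with $v<0$.
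The two adjacent vertices on its right have $v\leq0$, and one of them has $z\leq-1$.
They can only be joined by the line $v=0$, so they are $(0,0)$ and $(0,-1)$.
This excludes the lines $\ell_1(x)$ and $\ell_\theta(x)$ with $0<x<1$, which would cross one of the two edges.
A line $\ell_\theta(x)$ with $1<x<\theta$ would meet $v=0$ and $\ell_1(1)$ in adjacent double points.
So $\ell_\theta(x)$ can only be present for $x\in\{0,1,\theta\}$.
This forces $\theta-1=1$, and the claim follows.

(iii) Otherwise, $\ell_\theta(0)$ and $\ell_{\theta'}(\theta')$ meet in a point with $z>v>1$, which is double.
Let $Z_1$ and $Z_2$ be the adjacent vertices on its left, on these two lines respectively.
The point $Z_1$ has $v\geq1$, hence $z>v$, so it is on no line of slope~$1$.
The point $Z_2$ is not to the left of $\ell_{\theta'}(\theta')\cap\ell_1(0)$, so it has $v>1$ and $z>0$.
Thus $Z_2$ is on no vertical or horizontal line of $\A$.
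No line of $\A$ joins $Z_1$ and $Z_2$, a contradiction.
\end{proof}

\subsection{Lifting from a restriction}
\label{ssec:lift}

\begin{theorem}
\label{thm:lift}
Let $\A$ be irreducible.
If some restriction of $\A$ is a braid arrangement of rank at least~$3$, then $\A$ is a braid arrangement.
If some restriction is $\tD_n^k$ with $n\geq4$, then $\A$ is classical.
\end{theorem}

\begin{proof}
By induction and Lemma~\ref{lem:graph}(iii), we may assume that the restriction is $\A/h$ for a root $h$; in the second case we show that $\A$ is some $\tD_{n+1}^l$.
A \defn{lift} of a root of $\A/h$ is a root of $\A$ mapping to it.
A root is \defn{split} if it has more than one lift, that is, if its lifts are linked to $h$.
Some root is split, since $\A$ is irreducible.
There are two rules.
\begin{enumerate}[label=(S\arabic*)]
\item Two distinct split roots are linked.
\item Suppose that a plane contains exactly three roots $\bar u$, $\bar u'$, $\bar u-\bar u'$ of $\A/h$, and that the last is not split.
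Then either none is split and their three lifts are coplanar, or, after scaling $h$, the lifts are $u,u+h$, then $u',u'+h$, and $u-u'$.
\end{enumerate}
For both rules, localize $\A$ at the preimage of the plane and take a simple system $\{h,\eta,\kappa\}$.
Rule (S1) follows from Lemma~\ref{lem:graph}(iii).
For (S2), let $\kappa$ lift the root that is not split.
If $\eta$ is not linked to $h$, then $h$ forms a component by itself.
Otherwise, Lemma~\ref{lem:leaf3}(i) applies.

\emph{Braid case.}
Regard the roots $x_a-x_b$ as the edges of a complete graph on $\{1,\dots,n\}$, where $n\geq4$.
The split edges meet pairwise by (S1).
They cover all indices, since by (S2) no triangle has exactly one split edge.
So they are precisely the edges at one index, say $1$.
By (S2), we can scale $h$ so that the lifts of $x_1-x_a$ are $u_a$ and $u_a+h$ for all $a\geq2$, and the remaining lifts are the $u_a-u_b$.
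The roots of $\A$ are thus the differences of the affinely independent points $0,-h,u_2,\dots,u_n$.

\emph{The case $\tD_n^k$, with some $x_a\pm x_b$ split.}
As before, the index pairs of the split roots $x_a\pm x_b$ meet pairwise and cover all indices, so they have a common index, say $1$.
By (S2), all roots $x_1\pm x_a$ are split, with lifts $u_a^\pm$ and $u_a^\pm+h$.
The unique lift of $x_a-x_b$, for $a,b\geq2$, equals both $u_a^+-u_b^+$ and $u_b^--u_a^-$.
So $y_1:=(u_a^++u_a^-)/2$ does not depend on $a$.
Put $y_a:=(u_a^+-u_a^-)/2$ and $y_0:=y_1+h$.
The roots found so far are $y_0-y_1$, $y_0\pm y_a$, $y_1\pm y_a$, and $y_a\pm y_b$, for $a,b\geq2$.

By (S1), no root in $\spa(x_2,\dots,x_n)$ is split.
Hence $h$ forms a component of the preimage of this flat, and a root $x_a$ with $a\geq2$ lifts to $y_a$.
Lifts of $x_1$ lie in $\spa(y_0,y_1)$.
Consider the localization at $\spa(y_0,y_1,y_2)$ in the chart $y_2=1$.
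It consists of the four lines $y_0=\pm1$ and $y_1=\pm1$, some lines through the origin, and possibly the line at infinity.
A line through the origin other than an axis or a diagonal would contain two adjacent double points.
So the lifts of $x_1$ are among $y_0$, $y_1$, and $y_0+y_1$, up to scalars.
Finally, the span of the differences of $y_0,-y_1,y_2,y_3$ contains five of these six differences, and no other root except possibly the sixth, $y_0+y_1$.
The five alone do not form a simplicial arrangement.
Hence $y_0+y_1$ is a root, and $\A$ is some $\tD_{n+1}^l$.

\emph{The case $\tD_n^k$, with no $x_a\pm x_b$ split.}
The lifts of the simple roots of $\tD_n$ span a complement of $h$.
By (S2) and induction on the height, it contains the lifts of all $x_a\pm x_b$.
So the roots of $\A$ are $h$, the $y_a\pm y_b$, and the $y_a-sh$ with $s$ in certain finite sets $T_a\subset\R$.
We may assume $|T_1|\geq2$.
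For $b\geq2$, consider the irreducible localization at $\spa(y_1,y_b,h)$ in the chart $h=1$.
It consists of two diagonals, vertical lines at $T_1$, horizontal lines at $T_b$, and the line at infinity.

Let $t>0$ be the largest absolute value in $T_1\cup T_b$.
The diagonals meet the line at infinity in double points, so their outermost finite vertices are not double.
Therefore $t$ and $-t$ belong to both $T_1$ and $T_b$.
If $s\in T_1$ and $|s|<t$, then $(s,t)$ is double, so its adjacent vertices on the horizontal line are $(\pm t,t)$.
The adjacent vertex below is joined to both by lines of $\A$, so it lies on both diagonals, and $s=0$.
The same holds for $T_b$.
Thus every $T_a$ is $\{\pm t\}$ or $\{0,\pm t\}$, and with $y_0:=th$ we obtain some $\tD_{n+1}^l$.
\end{proof}

\begin{corollary}
\label{cor:one}
Let $\A$ be irreducible and $\mu(\alpha,\beta)=1$.
Then $\A$ is a braid arrangement, unless $\Gamma\setminus\{\alpha,\beta\}$ has exactly one component and this component is attached to both $\alpha$ and $\beta$.
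\end{corollary}

\begin{proof}
The claim is clear in rank~$2$.
Suppose first that some component of $\Gamma\setminus\{\alpha,\beta\}$ is not attached to $\alpha$.
Restrict by all nodes except $\alpha$, $\beta$, and one node of this component.
Then $\alpha$ becomes a leaf, and we conclude by Lemma~\ref{lem:leaf3}(i) and Theorem~\ref{thm:lift}.
The same applies to $\beta$.

It remains to rule out two components attached to both $\alpha$ and $\beta$.
By restricting, we may assume that $\Delta=\{\alpha,\beta,\gamma,\delta\}$, where $\gamma$ and $\delta$ are linked to $\alpha$ and $\beta$ but not to each other.
This arrangement is not a braid arrangement, as its graph has a cycle.
Scale the three roots of $\A/\{\gamma,\delta\}$ so that they sum to zero.
By Lemma~\ref{lem:product}, the lifts of each have as convex hull a possibly degenerate rectangle, with sides parallel to $\gamma$ and $\delta$.

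Consider any simple system $\{\alpha',\beta',\gamma',\delta'\}$ with $\gamma'=\pm\gamma$ and $\delta'=\pm\delta$, where $\alpha'$, $\beta'$, and $\alpha'+\beta'$ map to the three roots up to sign.
By the first paragraph, $\gamma'$ and $\delta'$ are linked to both $\alpha'$ and $\beta'$.
Lemma~\ref{lem:graph}(ii) gives roots $\alpha'+\beta'+s\gamma'$ and $\alpha'+\beta'+t\delta'$.
So $\alpha'$, $\beta'$, and $\alpha'+\beta'$ are the corners of their rectangles with the smallest $\gamma'$- and $\delta'$-coefficients.
Comparing the two signs of $\gamma'$, the width of the third rectangle in the direction $\gamma$ is the sum of the other two widths.
Each of the three roots can play the part of the third, so all three widths vanish.
This is impossible, as $\alpha$ is linked to $\gamma$.
\end{proof}

\subsection{Adding a leaf}
\label{ssec:ext}

\begin{lemma}
\label{lem:add}
Let $\alpha$ be a leaf of $\Gamma$ with neighbor $\beta=x_1-x_2$, let $\gamma=x_2-x_3\in\Delta$, and suppose that $\A_{\{\alpha,\beta,\gamma\}}$ is a braid arrangement.
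\begin{enumerate}
\item If $\A_{\Delta\setminus\alpha}$ is the braid arrangement on $x_1,\dots,x_n$, with region $x_1>\dots>x_n$, then $\A$ is a braid arrangement.
\item If $\A_{\Delta\setminus\alpha}$ is $\tD_n^k$, up to renumbering coordinates, with $n\geq4$ and a region on which $x_1>x_2>x_3>|x_a|$ for all $a\geq4$, then $\A$ is some $\tD_{n+1}^l$.
\end{enumerate}
\end{lemma}

\begin{proof}
Scale $\alpha$ so that $\alpha+\beta$ is a root, and write $\alpha=x_0-x_1$.
In both cases, $\alpha$ is linked to no root of $\A_{\Delta\setminus\alpha}$ that avoids $x_1$, so $\alpha=\alpha(K)$ for all regions $K$ on which $x_1$ is largest.
Crossing $\beta$ replaces $\alpha$ by $x_0-x_2$ and $\gamma$ by $x_1-x_3$, and these two are not linked.
Nor is $x_0-x_2$ linked to any $\delta\in\Delta\setminus\{\alpha,\beta,\gamma\}$, since $\alpha+\beta+t\delta$ has disconnected support for $t\neq0$.
Therefore
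\begin{equation}
\label{eq:swap}
x_0-x_2=\alpha(K)\quad\text{for all regions $K$ on which $x_2$ is largest.}
\end{equation}
In case (ii), ``largest'' refers to all the \defn{signed coordinates} $\pm x_1,\dots,\pm x_n$.

(i) Let $\rho\neq\alpha$ be a root in $P_\alpha$, and let $q$ be its coefficient of $x_1$.
Applying \eqref{eq:swap} to an order with $x_2$ first and $x_1$ last gives $q\leq0$.
Crossing $\alpha$ gives the simple system $x_1-x_0,\ x_0-x_2,\ x_2-x_3,\dots$, for which $\rho$ is still positive, so $q\geq0$.
Hence $q=0$, which says that $\rho$ has $\beta$-coefficient $1$.
Thus $\mu(\alpha,\beta)=1$, and Corollary~\ref{cor:one} applies.
The roots of $\A$ are then the differences of $x_0,\dots,x_n$.

(ii) Call a triple $(y_1,y_2,y_3)$ of signed coordinates with distinct indices \defn{good} if $x_0-y_1=\alpha(K)$ whenever $y_1$ is largest on $K$, and the roots in the span of the $x_0-y_i$ are the six differences of $x_0,y_1,y_2,y_3$.
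The triple $(x_1,x_2,x_3)$ is good.
By the argument for \eqref{eq:swap}, every permutation of a good triple is good.
If $y_4$ has a new index, then (i), applied to the span of $x_0-y_1,\dots,x_0-y_4$, shows that $(y_1,y_2,y_4)$ is good.
Since $n\geq4$, these moves show that all triples are good.

In particular, all $x_0\pm x_a$ are roots.
Take a region $K$ whose two largest signed coordinates are $y>y'$, and cross $x_0-y$.
The new simple roots are $y-x_0$, $x_0-y'$, and roots avoiding $x_0$ and $y$.
So every root in $P_\alpha$ other than $x_0-y$ has a nonnegative coefficient of $y$.
Applying this to all $y=\pm x_a$, the only possible further root is $x_0$.
\end{proof}

\subsection{Pairs with at most three ratios}
\label{ssec:few}

We return to the notation $\kappa$, $\eta$, $P$, $S$ of Section~\ref{ssec:leaves}.

\begin{lemma}
\label{lem:star}
If $\Delta\setminus\{\kappa,\eta\}=I\sqcup J$ with $|I|,|J|\geq2$ and no edge between $I$ and $J$, then $\mu(\kappa,\eta)\geq4$.
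\end{lemma}

\begin{proof}
By Lemma~\ref{lem:product}, $P$ is a product of two polytopes of dimension at least $2$.
Choose vertices $v_1,v_2,v_3$ of $P$ whose projections to both factors are affinely independent.
Their span contains no root of $\A_{I\cup J}$, as such a root lies in $\spa(I)$ or $\spa(J)$.
So all roots in $\spa(v_1,v_2,v_3)$ can be scaled to lie in $P$, and the $v_i$, being extreme, are the simple roots of this localization.
We pass to the localization with simple system $\{\kappa,v_1,v_2,v_3\}$, in which each $u_i:=\kappa+v_i$ is a root.

The top vertex of $P_\kappa$ in $\spa(\kappa,v_1,v_2)$ has both $v$-coefficients at least $1$, so it gives a level $\theta\geq2$.
The top vertex in $\spa(\kappa,v_1,v_2,v_3)$ then gives a level at least $\theta+1$.
Crossing $\kappa$ yields the simple system $\{-\kappa,u_1,u_2,u_3\}$, and each $-\kappa+u_i$ is a root.
The top vertex of $P_{-\kappa}$ is therefore $-\kappa+\sum c_iu_i$ with all $c_i\geq1$.
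With $\sigma=\sum c_i\geq3$, it equals $(\sigma-1)\kappa+\sum c_iv_i$, and gives the level $\sigma/(\sigma-1)\in(1,\frac32]$.
Together with $1$, these are four levels.
\end{proof}

Suppose next that $\A$ has rank $4$, that $\Gamma$ is a path $\gamma_1,\gamma_2,\eta,\kappa$, and that $\A_{\Delta\setminus\kappa}$ is a braid arrangement.
Write $\gamma_1=x_1-x_2$, $\gamma_2=x_2-x_3$, and $\eta=x_3-x_4$.
Then $P$ is the triangle with vertices $e_a=x_a-x_4$, for $a=1,2,3$, and the points of $S$ are of the form $p=\sum p_ae_a$ with $p_a\geq0$.
Crossing walls in $\spa(\gamma_1,\gamma_2)$ permutes the $e_a$ and keeps $\kappa$ a leaf.
For $\varnothing\neq I\subseteq\{1,2,3\}$, let $\Lambda(I)$ be the set of levels of the nonzero points of $S$ supported on $I$.

\begin{lemma}
\label{lem:leaf4}
In this situation, the following holds.
\begin{enumerate}
\item If $\mu(\kappa,\eta)\leq2$, then $\A$ is a braid arrangement, or it is some $\tD_4^k$ in the coordinates $x_1,\dots,x_4$, where $\kappa=2x_4$.
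\item If $\mu(\kappa,\eta)=3$, then $\Lambda(\{a\})=\{1\}$ for some $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ and $J$ be disjoint and nonempty.
Localize at the span of $\kappa$ and the $e_a$ with $a\in I\cup J$, and restrict by the differences within $I$ and within $J$.
This gives an arrangement as in Lemma~\ref{lem:leaf3}, in which $p$ has coordinates $\sum_{a\in I}p_a$ and $\sum_{a\in J}p_a$.
We refer to it as $(I,J)$.
We also put $x_4:=\kappa/2$ and $x_a:=e_a+x_4$.

(i) If $\Lambda(\{a,b\})=\{1\}$ for some pair, then $(\{a\},\{b\})$ is a braid arrangement by Lemma~\ref{lem:leaf3}(i), and so is $\A$ by Lemma~\ref{lem:add}(i), with $\kappa$ as the leaf.
Otherwise, every pair supports a point of the second level.
Lemma~\ref{lem:leaf3}(ii), applied to each $(\{a,b\},\{c\})$, shows that this level is $2$ and that all $p_c$ are integers.
So $S$ consists of $0$, the $e_a$, and points of the form $2e_a$ or $e_a+e_b$.
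If $2e_a\in S$, then $e_a+e_b\in S$ by the same lemma for $(\{a\},\{b\})$.
Hence all $e_a+e_b$ belong to $S$.
The roots $\kappa+e_a$, $\kappa+e_a+e_b$, and $\kappa+2e_a$ are $x_a+x_4$, $x_a+x_b$, and $2x_a$, which proves (i).

(ii) Suppose that every $\Lambda(\{a\})$ contains a level greater than $1$.
By Lemma~\ref{lem:leaf3}(iii), the sets $\Lambda(I)$ and $\Lambda(J)$ are equal and have two elements, for all disjoint nonempty $I$ and $J$.
By Lemma~\ref{lem:leaf3}(ii), the points of $S$ with a zero coordinate are then $0$ and all $e_a$, $2e_a$, $e_a+e_b$.
So $\A$ consists of $\tB_4$ and \defn{extra} roots
\[
(2-|p|)x_4+p_1x_1+p_2x_2+p_3x_3,\qquad p_1,p_2,p_3>0.
\]
Consider a region of $\tB_4$ inside $O=\{x_1,x_2,x_3>0\}$.
If two of its simple roots together involve $x_1$, $x_2$, and $x_3$, then one of them is some $x_a-x_b$, and the other is either a difference of the same kind or avoids $x_a$ and $x_b$.
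Thus no plane spanned by two of its simple roots contains an extra root.
If the region is also a region of $\A$, crossing a wall therefore has the same effect in $\A$ and in $\tB_4$.
Starting from $x_1>x_2>x_3>x_4>0$, we see that all regions of $\tB_4$ in $O$ are regions of $\A$.
So no extra root vanishes at a point of $O$, which forces $|p|=2$.
Then there are only two levels, a contradiction.
\end{proof}

Three levels can be excluded when the graph continues beyond $\kappa$.

\begin{lemma}
\label{lem:chain}
Let $\Delta=\{\gamma_1,\gamma_2,\eta,\kappa\}\sqcup N$, where the first four nodes induce a path in this order, and $N$ consists of two linked nodes and is attached to $\kappa$ only.
If $\A_{\{\gamma_1,\gamma_2,\eta\}}$ is a braid arrangement, then $\mu(\eta,\kappa)\neq3$.
\end{lemma}

\begin{proof}
Suppose that $\mu(\eta,\kappa)=3$.
Lemma~\ref{lem:leaf4}(ii) applies to $\A/N$, and after crossing walls in $\spa(\gamma_1,\gamma_2)$ we may assume that $\eta=e_a$ with $\Lambda(\{a\})=\{1\}$.
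Then $\eta$ is a leaf with a single ratio in $\A_{\{\eta,\kappa\}\cup N}$, so this localization is a braid arrangement by Corollary~\ref{cor:one}.

It follows that Lemma~\ref{lem:leaf4} also applies to $\A/\{\gamma_1,\gamma_2\}$, now with $\eta$ as the leaf and $\kappa$ as its neighbor.
Up to a common factor, the new levels are the reciprocals of the old ones.
In the braid arrangement above, $\eta$ is linked to each of the three vertices of the new triangle, and the three resulting roots have old level $1$.
They therefore have the largest new level.
Each vertex of the new triangle thus supports a level greater than $1$, contradicting Lemma~\ref{lem:leaf4}(ii).
\end{proof}

\section{Simplicial arrangements of large rank}
\label{sec:large}

In this section, $\A$ is irreducible.
Section~\ref{ssec:corank} extracts a good simple system from any flat of corank~$3$.
Section~\ref{ssec:many} treats flats with several components, and Section~\ref{ssec:find} shows that such flats exist.

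\subsection{Flats of corank three}
\label{ssec:corank}

Let $U$ be a flat of corank $3$.
Lemma~\ref{lem:three}(iii), applied to $\A/U$, yields a simple system $\Delta=J\sqcup\{\iota,\eta,\kappa\}$ with $\spa(J)=U$ such that
\begin{itemize}
\item every path from $\iota$ to $\kappa$ in $\Gamma$ passes through $\eta$,
\item $\mu(\iota,\eta)=1$ in $\A_{\Delta\setminus\kappa}$, and
\item $1\leq\mu(\eta,\kappa)\leq3$ in $\A_{\Delta\setminus\iota}$.
\end{itemize}
We call such a simple system \defn{adapted} to $U$, and identify the components of $U$ with those of the graph on $J$.
A component is \defn{outer} if it is attached to neither $\iota$ nor $\eta$, and \defn{inner} otherwise.
Let $\G$ be the localization at $\iota$, $\eta$, and the inner components.
The components of $\A_{\Delta\setminus\kappa}$ are $\G$ and the outer components.

\begin{lemma}
\label{lem:adapted}
\hfill
\begin{enumerate}
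\item At most one outer component has rank at least $2$.
\item $\G$ is a braid arrangement, unless there is exactly one inner component and it is attached to both $\iota$ and $\eta$.
\item There are at most three inner components.
If there are three, they can be named $L,M,R$ so that the graph of $\G$ is the path $L,\iota,M,\eta,R$.
In this case, $L\cup\{\iota\}\cup M$ is attached to no node outside it except $\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
If two outer components had rank at least $2$, we could restrict $\A_{\Delta\setminus\iota}$ by all other components.
Then $\eta$ would be a leaf with neighbor $\kappa$, contradicting Lemma~\ref{lem:star}.
Part (ii) is Corollary~\ref{cor:one}.
Part (iii) follows from (ii), since the graph of a braid arrangement is a path and $\eta$ separates $\iota$ from $\kappa$.
\end{proof}

\subsection{Flats with several components}
\label{ssec:many}

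\begin{theorem}
\label{thm:four}
If some flat of corank $3$ has at least four components of rank at least $2$, then $\A$ is classical.
\end{theorem}

\begin{proof}
Take an adapted simple system.
By Lemma~\ref{lem:adapted}, three of these components are $L$, $M$, $R$, and the fourth is outer.
Keep $\iota,\eta,\kappa$, two nodes $\gamma_1,\gamma_2$ of $M$, and a set $N$ of two nodes of the fourth component, and restrict by all other nodes.
By Lemma~\ref{lem:graph}(iii), the resulting arrangement $\A'$ has an induced path $\iota,\gamma_1,\gamma_2,\eta,\kappa$, and $N$ is connected and attached to $\kappa$ only.
The localization of $\A'$ at $\{\iota,\gamma_1,\gamma_2,\eta\}$ is a restriction of $\G$, hence a braid arrangement.

In the localization of $\A'$ at all nodes but $\iota$, we have $\mu(\eta,\kappa)\leq3$, and so $\mu(\eta,\kappa)\leq2$ by Lemma~\ref{lem:chain}.
Thus Lemma~\ref{lem:leaf4}(i) describes the localization of $\A'/N$ at $\{\gamma_1,\gamma_2,\eta,\kappa\}$.
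Lemma~\ref{lem:add}, with $\alpha=\iota$, shows that $\A'/N$ is classical of rank~$5$.
We conclude by Theorem~\ref{thm:lift}.
\end{proof}

\begin{corollary}
\label{cor:enough}
Each of the following conditions implies that $\A$ is classical.
\begin{enumerate}
\item Some flat of corank $1$ has a braid component of rank at least $8$ and another component of rank at least $2$.
\item Some flat of corank $1$ has a braid component of rank at least $13$.
\item Some flat of corank $3$ has three components of rank at least $3$ whose ranks sum to at least $11$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Deleting two suitable nodes from a path with at least $8$ nodes leaves three paths with at least $2$ nodes each.
So Theorem~\ref{thm:four} applies.

(ii) Delete two nodes to obtain a flat of corank $3$ with three components of ranks at least $3$, $4$, and $4$, and take an adapted simple system.
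At least two of the three are inner, so $\G$ is a braid arrangement.
If the third is outer, then $\G$ has rank at least $9$, and (i) applies to $\spa(\Delta\setminus\kappa)$.
Otherwise, the three components are $L,M,R$, and the path $L\cup\{\iota\}\cup M$ has at least $8$ nodes.
Delete $\eta$ and two suitable nodes of this path from $\Gamma$.
This leaves three paths with at least $2$ nodes each, and a fourth component containing $R$.
So Theorem~\ref{thm:four} applies.

(iii) Take an adapted simple system.
Again $\G$ is a braid arrangement.
If one of the three components is outer, then $\G$ has rank at least $8$ and (i) applies.
Otherwise, $\G$ has rank at least $13$ and (ii) applies.
\end{proof}

\subsection{Finding the flats}
\label{ssec:find}

Recall that a connected graph always has a node whose deletion leaves it connected.

\begin{lemma}
\label{lem:split}
If $\A$ has rank $r\geq7$, then some flat of corank $1$ has
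\begin{enumerate}[label=\textup{(\alph*)}]
\item a braid component of rank at least $r-2$, or
\item a braid component of rank $r-3$ and another component of rank $2$, or
\item exactly two components, of ranks $3$ and $r-4$, or of ranks $4$ and $r-5$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $d\in\{0,1,2\}$ maximal such that some flat of corank $3$ consists of a component $C$ of rank $r-3-d$ and a component $D$ of rank $d$.
For $d=0$, we take $D$ to be empty, and such a flat exists.
Note that $C$ has rank at least $2$.
Take an adapted simple system.

If $C$ is inner and $\G$ is a braid arrangement, then $\spa(\Delta\setminus\kappa)$ satisfies (a) or (b).
If $C$ is outer and $D$ is nonempty and outer, then $d=1$ by Lemma~\ref{lem:adapted}(i).
In this case $\iota$ and $\eta$ are linked, and together with $C$ minus a suitable node they span a flat with $d=2$, against maximality.

Two cases remain.
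If $C$ is inner and $\G$ is not a braid arrangement, then $C$ is attached to $\iota$, and $D$ is empty or outer.
The components of $\Gamma\setminus\eta$ are then $D\cup\{\kappa\}$ and $C\cup\{\iota\}$.
If $C$ is outer and $D$ is empty or inner, the components of $\Gamma\setminus\kappa$ are $D\cup\{\iota,\eta\}$ and $C$.
In both cases, we obtain a flat of corank $1$ with exactly two components, of ranks $d'\in\{d+1,d+2\}$ and $r-1-d'$.
If $d'\leq2$, deleting two suitable nodes from the second component contradicts the maximality of $d$.
So $d'\in\{3,4\}$, and (c) holds.
\end{proof}

\begin{theorem}
\label{thm:main}
Every irreducible simplicial arrangement of rank at least $15$ is classical.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:graph}(iii) and Theorem~\ref{thm:lift}, we may assume that the rank is $15$.
Apply Lemma~\ref{lem:split}.
In cases (a) and (b), we are done by Corollary~\ref{cor:enough}(ii) and (i).
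In case (c), we have a flat of corank $1$ with components $C$ of rank $c\in\{10,11\}$ and $D$ of rank $14-c\geq3$.

Apply Lemma~\ref{lem:split} again, now to $C$.
Adding $D$ to the resulting flat gives a flat of corank $2$ of $\A$, from which we delete one more node.
\begin{enumerate}[label=(\alph*)]
\item The braid component has rank at least $c-2\geq8$, and we cut it into two paths with at least $3$ nodes each.
Their ranks and that of $D$ sum to at least $(c-3)+(14-c)=11$, so Corollary~\ref{cor:enough}(iii) applies.
\item The braid component has rank $c-3\geq7$, and we cut it into two paths with at least $2$ nodes each.
Together with $D$ and the component of rank $2$, they satisfy the hypothesis of Theorem~\ref{thm:four}.
\item The larger of the two new components has rank at least $5$, and we delete a node that leaves it connected.
We obtain three components of rank at least $3$ and total rank $12$, so Corollary~\ref{cor:enough}(iii) applies.\qedhere
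\end{enumerate}
\end{proof}

\section{Congruence normality}
\label{sec:cn}

\subsection{Always congruence normal arrangements}

Fix a base region $B$.
A hyperplane $H$ \defn{cuts} a hyperplane $H'$ if, in the rank-$2$ localization that they span, $H$ is a wall of the region containing $B$ and $H'$ is not.
Reading showed that the lattice of regions of a simplicial arrangement is congruence uniform if and only if its directed graph on shards is acyclic \cite[Corollary~9-7.22]{Rea16}.
Every arrow of this graph lies over a cut, so it suffices that the cutting relation be acyclic.
Congruence uniform lattices are congruence normal, see \cite[Section~2.4]{CEL20}.

Classical arrangements are crystallographic, so at this point we could quote \cite[Corollary~4.3]{CEL20}.
The following version of the root poset argument given there also covers non-crystallographic cases.

\begin{theorem}
\label{thm:gap}
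Suppose that one can choose a pair of roots $\pm\rho$ for each hyperplane of $\A$ so that, for every region, each coefficient of a chosen root in the chosen simple roots is $0$ or has absolute value at least $1$.
Then the lattices of regions of $\A$ and of all its restrictions are congruence uniform, for every base region.
Crystallographic arrangements and finite Coxeter arrangements satisfy the hypothesis.
\end{theorem}

\begin{proof}
Take the chosen roots positive at an interior point $b$ of $B$.
Suppose that the hyperplane of $\alpha$ cuts that of $\rho$, and let $\{\alpha,\alpha'\}$ be the induced simple system of their plane.
It extends to a simple system of $\A$, so $\rho=s\alpha+t\alpha'$ with $s,t\geq1$.
Hence $\rho(b)>\alpha(b)$, and the cutting relation is acyclic.

For each hyperplane of $\A/U$, choose the shortest among the proportional nonzero images of chosen roots.
Let $\Delta\supseteq J$ be a simple system of chosen roots with $\spa(J)=U$, and let $\alpha\in\Delta\setminus J$.
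A chosen root whose image is $c\neq0$ times that of $\alpha$ has $\alpha$-coefficient $c$, so $|c|\geq1$.
Thus the images of $\Delta\setminus J$ are chosen roots of $\A/U$, and the hypothesis is inherited.

In the crystallographic case, the coefficients are integers.
In the Coxeter case, take roots of unit length; their nonzero coefficients have absolute value at least $1$ by \cite[Proposition~2.1]{Bri98}.
\end{proof}

\begin{corollary}
\label{cor:cn}
If $\A$ is an irreducible simplicial arrangement of rank at least $15$, then all of its lattices of regions are congruence uniform and congruence normal.
\end{corollary}

\begin{proof}
The arrangement $\tA_r$ is a Coxeter arrangement, and $\tD_r^k$ is obtained from $\tD_{r+k}$ by identifying $k$ disjoint pairs of coordinates.
Apply Theorems~\ref{thm:main} and~\ref{thm:gap}.
\end{proof}

\begin{example}
Of the $55$ always congruence normal arrangements in \cite{CEL20}, two are not crystallographic: $\tH_3$ and its point-line dual $\A(31,480)$.
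The latter was verified there by computer, and Question~3 of that article asks for a proof using the duality.
The roots of $\tH_4$ are the elements of the binary icosahedral group, and their nonzero imaginary parts point along the $15+10+6$ rotation axes of the icosahedron.
These axes are the vertices of $\tH_3$, so the dual arrangement is the restriction of $\tH_4$ to one of its hyperplanes.
Theorem~\ref{thm:gap} therefore covers all $55$ arrangements.
\end{example}

\subsection{Observations and questions}

By Theorem~\ref{thm:main}, there are exactly $r+2$ irreducible simplicial arrangements of rank $r\geq15$ up to linear isomorphism, and they are distinguished by their numbers of hyperplanes.
All are restrictions of Coxeter arrangements.
Since strongly inscribable arrangements are simplicial, this confirms \cite[Conjecture~1.7]{MS22} for irreducible arrangements of these ranks.
Cuts only occur within irreducible components, so a simplicial arrangement can fail to be congruence normal only if it has a component of rank between $3$ and $14$.

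Theorem~\ref{thm:four} needs rank at least $11$, so reaching rank $9$ would require a further argument.
We leave the following questions open.

\begin{description}
\item[Question 1] Is every irreducible simplicial arrangement of rank $9$ classical?
By Theorem~\ref{thm:lift}, this would give the optimal form of Theorem~\ref{thm:main}.
\item[Question 2] What is the largest rank of an irreducible simplicial arrangement with a lattice of regions that is not congruence normal?
\item[Question 3] In rank at least $3$, does every irreducible simplicial arrangement that is always congruence normal satisfy the hypothesis of Theorem~\ref{thm:gap}?
\end{description}

\end{document}
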